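\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=2.5cm]{geometry}

\title{Exact asymptotics of wavepacket spreading \\ for random polymer models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{defini}{Definition}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\uu}{{\bf u}}
\newcommand{\vv}{{\bf v}}
\newcommand{\YY}{{\bf Y}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Bb}{{\cal B}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Ii}{{\cal I}}
\newcommand{\Ll}{{\cal L}}
\newcommand{\Mm}{{\cal M}}
\newcommand{\Nn}{{\cal N}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Rr}{{\cal R}}
\newcommand{\Tt}{{\cal T}}
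\newcommand{\Xx}{{\cal X}}
\newcommand{\Yy}{{\cal Y}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Wr}{{\rm Wr}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\proofof}[1]{\noindent{\bf Proof} of #1. }
\newcommand{\qed}{\hfill $\Box$\vspace{.2cm}}

\begin{document}

\maketitle

\begin{abstract}
The long time behavior of the moments of the position operator is determined for random polymer models, without averaging over time. Let $2r$ be the highest order to which the Lyapunov exponent vanishes at a critical energy. For $q>\frac{1}{2r}$, the $q$th moment divided by $t^{q-\frac{1}{2r}}$ converges almost surely and in mean, and a formula for the positive limit is given. For $q=\frac{1}{2r}$ the expected moment is of order $\log t$, and all lower moments are bounded. No non-resonance condition is needed, but parabolic energies are excluded. In particular, the $t^{3/2}$ law of Dunlap, Wu and Phillips holds for almost every configuration of the random dimer model, at every coupling $0<\lambda<1$.
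\end{abstract}


\section{Introduction}

A particle placed at the origin of a disordered chain usually remains close to it forever. Whether it does so can be read off from the moments
\begin{equation}
\label{eq-moment}
M_q(t)\;=\;\langle 0|\,e^{\imath Ht}\,|X|^q\,e^{-\imath Ht}\,|0\rangle\;,\qquad q>0\;,
\end{equation}
where $H$ is the Hamiltonian on $\ell^2(\ZZ)$ and $X$ the position operator. The best known exception is the random dimer model, whose potential takes the values $\pm\lambda$ on pairs of neighboring sites, with probabilities $p_\pm$. For $0<\lambda<1$, Dunlap, Wu and Phillips \cite{DWP} predicted that $M_2(t)\approx C\,t^{3/2}$ in a typical sample. Krapivsky and Luck \cite{KL} refined the prediction: the disorder average of $M_q(t)$ should behave like $t^{q-\frac12}$ for $q>\frac12$, like $\log t$ for $q=\frac12$, and stay bounded for $q<\frac12$.

In this work we prove these predictions. In particular, for $0<\lambda<1$ and $q>\frac12$,
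\begin{equation}
\label{eq-dimer}
\lim_{t\to\infty}\;\frac{M_q(t)}{t^{q-\frac12}}
\;=\;K_{q,1}\;\frac{\bigl(2\sqrt{1-\lambda^2}\,\bigr)^{q-\frac12}}{\pi\,\lambda\,\sqrt{p_+p_-}}
\qquad\mbox{almost surely}\;,
\end{equation}
where $K_{q,1}\in(0,\infty)$ depends only on $q$. This is a special case of Theorem~\ref{theo-main}, which concerns general random polymer models.

\vspace{.2cm}

Let us compare with what has been proved before. Dynamical localization away from finitely many energies was obtained in \cite{BG,DSS}. Jitomirskaya, Schulz-Baldes and Stolz \cite{JSS} showed that the time average of $M_q$ is almost surely at least of order $T^{q-\frac12-\alpha}$ for every $\alpha>0$. Jitomirskaya and Schulz-Baldes \cite{JS} supplied the matching upper bound, and thus the exponents
\begin{equation}
\label{eq-JS}
\lim_{T\to\infty}\;\frac{1}{q\log T}\;\log\int_0^\infty\frac{dt}{T/2}\;e^{-\frac{2t}{T}}\;\EE\,M_q(t)
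\;=\;\max\Bigl\{0\,,\,1-\frac{1}{2q}\Bigr\}\;.
\end{equation}
This is the result improved here, and to our knowledge it has remained the strongest one on the growth of the moments in these models. It leaves a factor $T^{o(1)}$ undetermined and involves a time average. It also requires a quadratically vanishing Lyapunov exponent and two non-resonance conditions, one of which fails for dimers with $\lambda=1/\sqrt2$. All of these restrictions are lifted below. More recent work deals with the eigenvalue statistics of polymer models \cite{HN} and with transport near parabolic energies of other chains \cite{LWZ,NX}. Nakano and Xia \cite{NX} find exact time-averaged exponents in such a case, but neither amplitudes nor a law at fixed time.

\vspace{.2cm}

The growth of the moments comes from energies whose localization length is of order $t$. There the transfer matrices are close to those of a Dirac operator with white noise potential. Limits of this kind are known \cite{BR,KVV,SV}; the limit operator is studied in \cite{DL} and goes back in the physics literature to \cite{Ber}. We need a version with a rate, for two complex energies at once. It shows that distinct energies decouple, so that the integral over the energy is self-averaging. The time average is then removed by a Tauberian argument. This requires bounds at fixed time that lose nothing when distance and time are comparable. Bounds without time averaging were obtained by contour integration in \cite{DT}; here we use the continuity equation instead, which preserves the orthogonality of different energies.

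\vspace{.2cm}

The models and results are described in the next section. Section~\ref{sec-strategy} collects the deterministic tools. Section~\ref{sec-loc} treats the non-critical energies, and Section~\ref{sec-crit} the vicinity of a critical one, which proves Theorems~\ref{theo-lyap} and \ref{theo-tail}. The diffusion approximation follows in Section~\ref{sec-diff}, and the proof of Theorem~\ref{theo-main} in Section~\ref{sec-proof}. An averaging estimate is deferred to the appendix.


\section{Models and results}

We consider Jacobi matrices
$$
(H\psi)(n)\;=\;t_{n+1}\,\psi(n+1)+v_n\,\psi(n)+t_n\,\psi(n-1)\;,\qquad t_n>0\;,\quad v_n\in\RR\;.
$$
Two polymers are given, that is, two finite strings of pairs $(t,v)$, of lengths $L_\pm$. They have probabilities $p_+\in(0,1)$ and $p_-=1-p_+$. We write $\langle c\rangle=p_+c_++p_-c_-$ and $\bar L=\langle L\rangle$. The $k$th polymer of the chain has type $\sigma_k\in\{+,-\}$ and occupies the sites $x_k\le n<x_{k+1}$, where $x_0\le0<x_1$. The $\sigma_k$ with $k\neq0$ are independent with law $p_\pm$. Independently of them, each possible pair $(\sigma_0,x_0)$ has probability $p_{\sigma_0}/\bar L$. This is the stationary random polymer model of \cite{JSS,JS}.

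For a solution of $Hu=zu$, the vectors $\uu(n)=(t_nu(n),u(n-1))$ satisfy
$$
\uu(n+1)\;=\;\begin{pmatrix}(z-v_n)\,t_n^{-1}&-t_n\\ t_n^{-1}&0\end{pmatrix}\uu(n)\;.
$$
The products of these matrices over the two polymers are denoted by $T^z_\pm$, and $\Tt^z(k,m)$ is the matrix sending $\uu(x_m)$ to $\uu(x_k)$. The Lyapunov exponent is $\gamma(E)=\lim_k(k\bar L)^{-1}\,\EE\log\|\Tt^E(k,0)\|$.

\begin{defini}
Let $E\in\RR$ be such that $T^E_+$ and $T^E_-$ commute. Then $E$ is critical if each of them is elliptic or equal to $\pm\one$. It is parabolic if one of them has trace $\pm2$ without being equal to $\pm\one$.
\end{defini}

\noindent{\bf Standing hypothesis.} {\it The matrices $T_\pm^E$ do not commute for all $E$, there is a critical energy, and there is no parabolic energy.}

\vspace{.2cm}

There are then finitely many critical energies. The proof of \eqref{eq-JS} in \cite{JS} uses that $\gamma>0$ at all other energies, which rules out parabolic energies as well. Here $\gamma$ is allowed to have further zeros. The dimer model satisfies the hypothesis for all $0<\lambda<1$, because the two traces $(E\mp\lambda)^2-2$ never have modulus $2$ simultaneously.

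\begin{theo}
\label{theo-lyap}
For every critical energy $E_c$ there are $r\in\NN$ and $D>0$ such that
$$
\gamma(E_c+\epsilon)\;=\;D\,\epsilon^{2r}+\Oo(\epsilon^{2r+1})\;.
$$
\end{theo}

We call $r$ the order of $E_c$. Under non-resonance conditions such an expansion is in \cite{JSS}, and resonant cases are studied in \cite{Sch}. Let $\Ee$ be the set of critical energies of maximal order. Unless a single critical energy is being discussed, $r$ denotes this maximal order.

\begin{theo}
\label{theo-tail}
There is a constant $C$ such that for all $N\ge1$
$$
\EE\;\sup_{t\in\RR}\;\sum_{|n|>N}|\langle n|e^{-\imath Ht}|0\rangle|^2\;\le\;C\,N^{-\frac1{2r}}\;.
$$
\end{theo}

This bound is optimal up to the constant, see Lemma~\ref{lem-lower}.

\vspace{.2cm}

Besides $D$, the main result involves a velocity and a local density of states for each critical energy. Let $j(\uu)=\Im m(\overline{\uu_1}\,\uu_2)$ be the current on $\CC^2$, and let $B_\pm=(T^{E_c}_\pm)^{-1}\partial_ET^{E_c}_\pm$. If one of $T_\pm^{E_c}$ is elliptic, let $e_0$ be an eigenvector of it with $j(e_0)=1$. Otherwise $\langle B\rangle$ has non-real eigenvalues (Lemma~\ref{lem-normal}), and $e_0$ is an eigenvector of $\langle B\rangle$ with $j(e_0)=1$. Let $u_0$ solve $Hu_0=E_cu_0$ with $\uu_0(x_0)=e_0$. It has no zeros, and every $\uu_0(x_k)$ equals $e_0$ up to a phase. Hence the sum of $|u_0(n)|^2$ over a polymer of type $\pm$ is a number $\tau_\pm>0$ depending only on the type. We set
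$$
V\;=\;\frac{2\,\bar L}{\langle\tau\rangle}\;,\qquad\qquad\rho\;=\;\frac{|u_0(0)|^2}{2\pi}\;.
$$
The configuration enters $\rho$ only through $(\sigma_0,x_0)$, and $\EE\,\rho=(\pi V)^{-1}$.

The remaining ingredient does not depend on the model. Let $W$ be a complex Brownian motion with $\EE|W_x|^2=x$. For $\kappa\ge0$ consider the It\^o equation
\begin{equation}
\label{eq-SDE}
d\Yy_x\;=\;\begin{pmatrix}(\frac\kappa2-\zeta)\,dx&\sqrt\kappa\;d\overline{W}_x\\ \sqrt\kappa\;dW_x&(\frac\kappa2+\zeta)\,dx\end{pmatrix}\Yy_x\;,\qquad\Yy_0=\one\;,
\end{equation}
for now with $\zeta=1$. As shown in Section~\ref{sec-diff}, there is a unique random $w$ in the unit disc such that $(\alpha_x,\beta_x)=\Yy_x(1,w)$ satisfies $|\alpha_x|>|\beta_x|$ for all $x\ge0$. With an independent copy $\tilde w$ of $w$, define
\begin{equation}
\label{eq-Psi}
\Psi(\kappa,x)\;=\;\EE\;\frac{(1+|\tilde w|^2)\,(|\alpha_x|^2-|\beta_x|^2)}{1-|w\tilde w|^2}\;,
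\end{equation}
$$
K_{q,r}\;=\;\frac{q\;2^{q-\frac1r}}{\Gamma(q+1-\frac1{2r})}\int_0^\infty dx\;x^{q-1}\int_\RR ds\;\Psi(s^{2r},x)\;.
$$
We can now state the main result.

\begin{theo}
\label{theo-main}
Consider a random polymer model satisfying the standing hypothesis.

\noindent{\rm (i)} If $q>\frac1{2r}$, then $0<K_{q,r}<\infty$ and, almost surely and in $L^1(\PP)$,
$$
\lim_{t\to\infty}\;\frac{M_q(t)}{t^{q-\frac1{2r}}}\;=\;K_{q,r}\sum_{E_c\in\Ee}\rho\;V^{q-\frac1{2r}}\,D^{-\frac1{2r}}\;.
$$
{\rm (ii)} If $q=\frac1{2r}$, there are $c,C>0$ such that $c\log t\le\EE\,M_q(t)\le C\log t$ for all large $t$.

\noindent{\rm (iii)} If $0<q<\frac1{2r}$, then $\EE\,\sup_tM_q(t)<\infty$.
\end{theo}

For dimers, $\Ee=\{\pm\lambda\}$, $r=1$, $V=2\sqrt{1-\lambda^2}$, $\rho=(\pi V)^{-1}$ and $D=p_\pm\lambda^2/(p_\mp V^2)$, as computed in Section~\ref{sec-crit}. This gives \eqref{eq-dimer}. As a check, the amplitudes of $\EE\,M_2$ measured in \cite{KL} at $\lambda=0.6$ and $\lambda=0.8$ correspond to $K_{2,1}\approx1.96$ and $K_{2,1}\approx1.91$.

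Two questions are not settled here. We do not identify a limit in (ii). Nor do we treat parabolic energies, which occur for dimers with $\lambda=1$ and for which other exponents are expected \cite{DWP,KL,NX}.

Below, $c$ and $C$ are positive non-random constants which may change from line to line, and $C_\omega$ is almost surely finite. The bias in the law of $\sigma_0$ only affects constants in upper bounds and will not be mentioned again.


\section{A strategy for bounds without time averaging}
\label{sec-strategy}

In this section the configuration is fixed. It is convenient to count distances in polymers. Let $\hat X$ be multiplication by $k$ on the $k$th polymer, so that $|\hat X|\le|X|\le C(|\hat X|+1)$. Let $\chi_N$ be the projection on $\{|\hat X|>N\}$ and
$$
P_t(N)\;=\;\|\chi_N\,e^{-\imath Ht}|0\rangle\|^2\;,\qquad\bar P_T(N)\;=\;\int_0^\infty\frac{dt}{T/2}\;e^{-\frac{2t}T}\,P_t(N)\;.
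$$
The power series of the exponential gives the ballistic bound
\begin{equation}
\label{eq-ball}
P_t(N)\;\le\;C\,e^{-N}\;,\qquad N\ge C\,|t|\;.
\end{equation}
Let $\mu_n$ be the spectral measure of $|n\rangle$. For $z=E+\imath\eta$, $\eta>0$, set $G^z=(H-z)^{-1}$ and $J_N(z)=\eta\,\|\chi_NG^z|0\rangle\|^2$. Plancherel's theorem gives
\begin{equation}
\label{eq-Planch}
\bar P_T(N)\;=\;\int_\RR\frac{dE}{\pi}\;J_N\bigl(E+\tfrac\imath T\bigr)\;,
\end{equation}
and likewise for any other initial state. Every solution of $Hu=zu$ obeys
\begin{equation}
\label{eq-current}
j(\uu(n))-j(\uu(n+1))\;=\;\eta\,|u(n)|^2\;.
\end{equation}
Let $u_\pm$ be the solutions that are square summable at $\pm\infty$, and $\Wr=\det(\uu_+,\uu_-)$. Then $\pm j(\uu_\pm)>0$ and $G^z(n,m)=u_-(n)u_+(m)/\Wr$ for $n\le m$. Splitting $J_k=J_k^++J_k^-$ into the contributions of the two half-lines, we get
\begin{equation}
\label{eq-J}
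J_k^+(z)\;=\;\frac{|u_-(0)|^2\;j(\uu_+(x_{k+1}))}{|\Wr|^2}\;.
\end{equation}

\begin{proposi}
\label{prop-fixedtime}
For small $\delta>0$, $N\in\NN$ and $0\le t\le T$,
$$
P_t(2N)\;\le\;C\,\delta\sum_{E_c\in\Ee}\Im m\,G^{E_c+\imath\delta}(0,0)\;+\;C\,\frac TN\int_{\dist(E,\Ee)>\delta}dE\;J_N\bigl(E+\tfrac\imath T\bigr)\;.
$$
\end{proposi}

\proof
Let $f(t)=e^{-t/T}e^{-\imath Ht}|0\rangle$ for $t\ge0$, and $f(t)=0$ for $t<0$. Its Fourier transform is $\hat f(E)=\int dt\,e^{\imath Et}f(t)=-\imath\,G^{E+\imath/T}|0\rangle$. Choose a Schwartz function $\phi$ with $1_{[-1,1]}\le\hat\phi\le1_{[-2,2]}$. Write $f=f_0+f_1$, where $\hat f_0(E)=\sum_{E_c}\hat\phi((E-E_c)/\delta)\hat f(E)$. Thus
$$
f_0(t)\;=\;\sum_{E_c}e^{-\imath E_ct}\int_0^\infty ds\;\delta\,\phi(\delta(t-s))\,e^{-s/T}\;e^{-\imath(H-E_c)s}|0\rangle\;.
$$
The scalar weight in this integral, extended by zero to $s<0$, has $L^1$ norm at most $C$ and total variation at most $C\delta$. Its Fourier transform at $y$ is therefore bounded by $C\delta/|y-\imath\delta|$. By the spectral theorem, $\|f_0(t)\|^2$ is bounded by the first term of the claim.

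Away from the site $0$, one has $\partial_tf_1=-(\imath H+T^{-1})f_1$. Let $\varphi$ be the function of $|\hat X|$ which vanishes up to $N+1$, equals $1$ from $2N+1$ on, and is linear in between. Then
\begin{equation}
\label{eq-Heis}
\partial_t\langle f_1|\varphi|f_1\rangle\;\le\;|\langle f_1|[H,\varphi]|f_1\rangle|\;\le\;\frac CN\;\|\chi_Nf_1\|^2\;.
\end{equation}
Integrate from $-\infty$ and apply Plancherel's theorem. As $\hat f_1$ vanishes within distance $\delta$ of $\Ee$, this bounds $\|\chi_{2N}f_1(t)\|^2$ by the second term.
\qed

The next lemma will allow us to add up small energy windows without loss.

\begin{lemma}
\label{lem-orth}
Let $\psi=\sum_I\psi_I$ with $\psi_I=1_I(H)\psi$, where the $I$ are disjoint intervals of lengths between $\frac1{2\ell}$ and $\frac1\ell$. Then
$$
N^2\,\|\chi_N\psi\|^2\;\le\;C\sum_I\|\hat X\psi_I\|^2+C\,\ell^2\,\|\psi\|^2\;.
$$
\end{lemma}

\proof
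Set $A=\min\{|\hat X|,N\}$ and $\tilde A=\int ds\,\phi(s)\,e^{\imath\ell sH}Ae^{-\imath\ell sH}$, with $\phi$ as above. Since $\|[H,A]\|\le C$, one has $\|A-\tilde A\|\le C\ell$. The spectral support of $\tilde A\psi_I$ lies within $2/\ell$ of $I$, so each of these vectors is orthogonal to all but boundedly many others. Hence $\|\tilde A\psi\|^2\le C\sum_I\|\tilde A\psi_I\|^2$. Now replace $\tilde A$ by $A$ on both sides.
\qed


\section{Uniform bounds away from the critical energies}
\label{sec-loc}

For a set $\Delta$ of energies, let
$$
\Mm_N(\Delta)\;=\;\Bigl(\EE\sup_{|f|\le1_\Delta}\|\chi_Nf(H)|0\rangle\|^2\Bigr)^{\frac12}\;.
$$
This is monotone and subadditive in $\Delta$. Moreover $\Mm_N(\Delta)^2\le\Nn(\Delta)$, where $\Nn=\EE\,\mu_0$ is the density of states measure. The aim of this section is the following bound, in which only $\frac35>\frac12$ matters.

\begin{proposi}
\label{prop-noncrit}
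Let $\Sigma$ be a finite union of compact intervals containing no critical energy. Then $\Mm_N(\Sigma)^2\le C\,N^{-\frac35}$.
\end{proposi}

By the eigenfunction expansion of a Jacobi matrix, there are a positive measure $\hat\mu$ and real solutions $u^E_1,u^E_2$ with $\langle n|f(H)|m\rangle=\int\hat\mu(dE)f(E)\sum_iu_i^E(n)u_i^E(m)$. Set
$$
R_k(E)^2=\sum_{i=1,2}\|\uu_i^E(x_k)\|^2\;,\qquad\nu_k(I)=\int_Id\hat\mu\;R_k^2\;,\qquad Q_I(k)=\int_Id\hat\mu\;R_0R_k\;.
$$
Then $\nu_k\le C(\mu_{x_k}+\mu_{x_k-1})$ and $Q_I(k)^2\le\nu_0(I)\nu_k(I)$. If $|f|\le1_I$, the restriction of $f(H)|0\rangle$ to the $k$th polymer has norm at most $C\,Q_I(k)$. Given $L\in\NN$ and a probability vector $(\pi_i)_{|i|\le L}$, define
$$
S_k(E)\;=\;\sum_{|i|\le L}\pi_i\;\Tt^E(k+i,k)^t\,\Tt^E(k+i,k)\;,\qquad F_k\;=\;\Tr\,S_k^{-1}\;=\;\frac{\Tr\,S_k}{\det S_k}\;.
$$
The following lemma eliminates double resonances, in the spirit of \cite{BDF,JZ,MS}. It will also be used near critical energies.

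\begin{lemma}
\label{lem-double}
Let a compact interval $\Delta$ be divided into $M$ intervals $I$, and let $\Bb_k=\{E\in\Delta\,|\,F_k(E)\ge\delta\}$ with $\delta\le1$. Suppose, for all $k$, $I$ and $E\in\Delta$, that $\PP(E\in\Bb_k)\le\delta$, that $\Bb_k$ has at most $M'$ components, and that $\EE\,\nu_k(I)^4\le\bar\nu^4$. Then
$$
\sum_I\EE\,Q_I(k)^2\;\le\;C\,\bar\nu^2\,(M+M')\,\delta^{\frac12}\;,\qquad|k|\ge2L\;.
$$
\end{lemma}

\proof
Call $I$ bad if its closure meets $\Bb_0\cap\Bb_k$. The smallest point of this intersection is the left endpoint of $I$, or of a component of $\Bb_0$ or $\Bb_k$. As $\Bb_0$ and $\Bb_k$ are independent, the expected number of bad intervals is at most $C(M+M')\delta$. By the Cauchy-Schwarz inequality, they contribute at most $\bar\nu^2\sum_I\PP(I\mbox{ bad})^{\frac12}\le C\bar\nu^2(M+M')\delta^{\frac12}$.

For $E\notin\Bb_k$ one has $R_k^2\le\delta\sum_i\pi_iR_{k+i}^2$, and similarly for $k=0$. Hence, if $I$ is not bad,
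$$
Q_I(k)^2\;\le\;2\,\delta\sum_i\pi_i\,\bigl(\nu_0(I)\,\nu_{k+i}(I)+\nu_i(I)\,\nu_k(I)\bigr)\;,
$$
and the expectation of the right side is at most $4\delta\bar\nu^2$.
\qed

We next examine the group generated by $T_\pm^E$, for $E\in\Sigma$. If neither generator is hyperbolic, they do not commute, by the standing hypothesis. Then $\Tr(T_+T_-T_+^{-1}T_-^{-1})>2$, as one sees by conjugating an elliptic generator to a rotation, or two parabolic ones to upper and lower triangular form. By compactness, one of $T_+$, $T_-$, $T_+T_-T_+^{-1}T_-^{-1}$ thus has trace of modulus at least $2+c$.

Let $\Xx\subset\Sigma$ be the set of energies at which the group has a finite orbit in the projective line $\RR P^1$. Such an orbit consists of fixed points of the hyperbolic element. So either $T_\pm$ have a common eigenvector, and $\Tr(T_+T_-T_+^{-1}T_-^{-1})=2$, or one of them exchanges two lines and has trace $0$. None of these polynomial equations holds identically; the first fails where $T_+$ is elliptic and does not commute with $T_-$. Hence $\Xx$ is finite. For $E\in\Sigma\setminus\Xx$ set
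$$
m\;=\;m(E)\;=\;1+\log^+\frac1{\dist(E,\Xx)}\;.
$$
Let $A_1,A_2,\ldots$ be independent matrices, equal to $\one$ with probability $\frac12$ and to $T^E_\pm$ with probability $\frac12p_\pm$. Erasing the factors $\one$ identifies their products of length at most $L$ with transfer matrices over at most $L$ polymers.

\begin{lemma}
\label{lem-nonconc}
There are $k_0$ and $C_1$ such that, for all $E\in\Sigma\setminus\Xx$ and all unit vectors $\vv,\vv'\in\RR^2$,
$$
\PP\bigl(\,|\det(A_{k_0}\cdots A_1\vv,\vv')|\le e^{-C_1m}\bigr)\;\le\;\tfrac1{10}\;.
$$
\end{lemma}

\proof
Let $f_n$ be the law of the line through $A_n\cdots A_1\vv$. It lives on an orbit, which is an infinite connected graph of bounded degree, and $f_{n+1}=\frac12f_n+\frac12\langle f_n\circ T^{-1}\rangle$. In particular $\max f_n$ does not increase. If $\max f_n>\frac1{10}$, a simple path of $20$ edges starting at the maximum contains a vertex with $f_n\le\frac1{20}$, hence an edge across which $f_n$ changes by at least $\frac1{400}$. Then $\|f_{n+1}\|_2^2\le\|f_n\|_2^2-c$. Therefore $\max f_{k_0}\le\frac1{10}$ for a $k_0$ depending only on $p_\pm$.

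Let $d(E)$ be the minimum of $\max_{A\in{\cal A}}|\det(A\vv,\vv')|$ over all unit $\vv,\vv'$ and all sets ${\cal A}$ of words $A_{k_0}\cdots A_1$ of total probability exceeding $\frac1{10}$. This function is continuous, semialgebraic, and positive outside $\Xx$. The {\L}ojasiewicz inequality \cite[Section 2.6]{BCR} gives $d(E)\ge c\min\{1,\dist(E,\Xx)\}^C$, which implies the claim.
\qed

The next proof is a quantitative form of Furstenberg's argument \cite{Fur}, see also \cite{SVW}.

\begin{lemma}
\label{lem-gap}
For $E\in\Sigma\setminus\Xx$, one has $\EE\,\|A_n\cdots A_1\|^{-1}\le e^{-cn/m^2}$.
\end{lemma}

\proof
Let $A$ be the hyperbolic element found above. By Lemma~\ref{lem-nonconc}, some word $A'$ of length at most $k_0$ moves both fixed points of $A$ to a distance at least $e^{-Cm}$ from both of them. Let $U^\pm$ be the neighborhoods of radius $e^{-C'm}$ of the attracting and the repelling point, and $U=U^+\cup U^-$. For large $C'$ one has $A'U\cap U=\emptyset$. Some power $A^k$ with $k\le Cm$ maps the complement of $U^-$ into $U^+$.

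The formula $(\varpi(g)f)(\vv)=\|g^{-1}\vv\|^{-1}f(g^{-1}\vv)$ defines a unitary representation on $L^2(\RR P^1)$. Let $\|f\|=1$ and $\theta=\max_\pm\|\varpi(T_\pm)f-f\|$. A word of length $k$ changes the mass of any set under $\nu=|f|^2d\vv$ by at most $2k\theta$. Hence $\nu(U^+)\ge1-\nu(U^-)-Cm\theta$. The disjoint sets $U$ and $A'U$ thus both have mass at least $1-Cm\theta$, so that $\theta\ge c/m$. It follows that
$$
\|\EE\,\varpi(A_1)f\|^2\;=\;1-\tfrac12\,\EE\,\|\varpi(A_1)f-\varpi(A_2)f\|^2\;\le\;1-c\,m^{-2}\;.
$$
It remains to note that $\|g\|^{-1}\le\langle1|\varpi(g)1\rangle$.
\qed

The following bound uses a sequence of trials, a simple relative of the constructions in \cite{Gou}.

\begin{lemma}
\label{lem-regular}
Let $\pi$ be uniform and $L$ large. If $m(E)\le L^{0.33}$, then $\PP(F_k(E)\ge L^{-10})\le L^{-10}$.
\end{lemma}

\proof
We may take $k=0$. Fix a large constant $K$. A trial consists of $k_0$ steps, with product $A$, followed by further steps until their product $A'$ first has norm at least $e^{Km}$. Then $\|A'A\|\le e^{2Km}$. Apply Lemma~\ref{lem-nonconc} with $\vv'$ the most contracted direction of $A'$, which is independent of $A$. It shows that, whatever the past, a trial stretches the current vector by at least $e^{Km/2}$ with probability at least $\frac9{10}$.

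Perform $n=\lceil\log^2L\rceil$ trials. By Hoeffding's inequality, at least $\frac56n$ of them succeed, except with probability $e^{-cn}$. The total stretching is then at least $e^{Kmn/12}\ge e^n$. By Lemma~\ref{lem-gap}, no trial needs more than $k_0+L^{0.995}$ steps, except with probability $n\exp(-cL^{0.335})$. So for every fixed unit vector $\vv$ there is, with probability at least $1-Ce^{-cn}$, some $0\le i\le L$ such that
$$
\|\Tt^E(i,0)\vv\|\;\ge\;e^n\;,\qquad\|\Tt^E(i,0)\|\;\le\;e^{2Kmn}\;.
$$
Again by Lemma~\ref{lem-gap}, there is $0\le i'\le L$ with $\|\Tt^E(-i',0)\|\ge\exp(cL^{0.34})$, except with probability $\exp(-cL^{0.34})$. Take for $\vv$ the most contracted direction of this matrix, which depends only on the left half-line. Let $\vv'$ be any unit vector. If $|\det(\vv,\vv')|\ge e^{-2Kmn}$, then $\|\Tt^E(-i',0)\vv'\|\ge e^n$. Otherwise $\|\Tt^E(i,0)\vv'\|\ge e^n-2$. Thus $S_0\ge(e^n-2)^2/(2L+1)$.
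\qed

\begin{lemma}
\label{lem-DOS}
For $E_0\in\Xx$ and small $\delta$, one has $\Nn([E_0-\delta,E_0+\delta])\le C\,|\log\delta|^{-1.9}$.
\end{lemma}

\proof
Consider a box of $L=\lfloor|\log\delta|^{1.9}\rfloor$ polymers. Let $u$ be a real solution at $E_0$ starting in a finite orbit, and $r_n=\|\uu(n)\|$. Then $\log r_{x_k}$ is an additive functional of a finite irreducible Markov chain. It is therefore the sum of a linear function of $k$, a martingale with bounded increments and a bounded term. Suppose that the slope is non-negative; otherwise exchange left and right below. By Azuma's inequality, with probability at least $1-1/L$ one has $r_i/r_n\le\varrho=\exp(C\sqrt{L\log L})$ for all $i\le n$ in the box.

Assume that, on this event, the restriction of $H$ to the box has three eigenvalues within $2\delta$ of $E_0$. Some normalized combination $\psi$ of the eigenvectors vanishes at both end sites, so that $\|(H-E_0)\psi\|\le2\delta$ on the whole line. Let $a_n$ and $b_n$ be the components of $(t_n\psi(n),\psi(n-1))$ parallel and orthogonal to $\uu(n)$. Then
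$$
b_{n+1}\;=\;\frac{r_n}{r_{n+1}}\,b_n+\Oo(\delta)\;,\qquad a_n\;=\;\frac{r_n}{r_{n+1}}\,a_{n+1}+\Oo(|b_n|+\delta)\;.
$$
Solving the first recursion from the left and the second from the right gives $1\le C\delta L^3\varrho^2$, which is false for small $\delta$. So the expected number of such eigenvalues is bounded. Cutting the chain into boxes is a perturbation of rank two per box, whence the bound $C/L$.
\qed

\proofof{Proposition~\ref{prop-noncrit}}
The set $\Sigma_N=\{E\in\Sigma\,|\,m(E)\le(N/4)^{0.33}\}$ consists of boundedly many intervals. On each of them, for $|k|>N$, apply Lemmata~\ref{lem-double} and \ref{lem-regular} with $L=\lfloor|k|/2\rfloor$, $M=1$, $\bar\nu=C$ and $\delta=L^{-10}$. One has $M'\le CL$, since $\Tr\,S_k-\delta\det S_k$ is a polynomial of degree at most $CL$. Summing over $k$ gives $\Mm_N(\Sigma_N)^2\le CN^{-3}$. By Lemma~\ref{lem-DOS}, $\Nn(\Sigma\setminus\Sigma_N)\le CN^{-0.627}$.
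\qed


\section{Probabilistic estimates near a critical energy}
\label{sec-crit}

Fix a critical energy $E_c$. We write $z=E_c+\epsilon+\imath\eta$, with $|\epsilon|\le4\epsilon_0$ and $0\le\eta\le\epsilon_0$ for a small $\epsilon_0$. If $j(e)=1$, then $j(\alpha e+\beta\bar e)=|\alpha|^2-|\beta|^2$ and $\det(e,\bar e)=-2\imath$. In the basis $e,\bar e$ one has
\begin{equation}
\label{eq-normal}
T_\pm^{E_c+\epsilon}\;=\;\frac{U_{\theta_\pm}}{\sqrt{1-|\xi_\pm|^2}}\begin{pmatrix}1&\bar\xi_\pm\\ \xi_\pm&1\end{pmatrix}\;,\qquad U_\theta\;=\;\begin{pmatrix}e^{\imath\theta}&0\\0&e^{-\imath\theta}\end{pmatrix}\;,
\end{equation}
for some phases $\theta_\pm$ and reflection coefficients $\xi_\pm$. We choose the basis so that the reflection is centered.

\begin{lemma}
\label{lem-normal}
There is a real analytic $e=e(\epsilon)$ with $j(e)=1$ and $e(0)=e_0$, such that $\langle\xi\rangle=0$. Moreover $\xi_\pm(0)=0$ and $\theta_\pm'(0)=\frac12\tau_\pm$. In the basis $e_0,\bar e_0$, the diagonal of $B_\pm$ is $\frac\imath2\tau_\pm\,(1,-1)$.
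\end{lemma}

\proof
Expand \eqref{eq-current}, summed over a polymer, to first order in $\eta$ at $\epsilon=0$. For the initial vector $e_0$, this gives the diagonal of the real traceless matrix $B_\pm$. For a real initial vector $\uu$, it gives $\det(\uu,B_\pm\uu)=-\sum_n|u(n)|^2$. If both $T_\pm^{E_c}$ are scalar, then $L_\pm\ge2$ and this is negative for $\uu\neq0$. So $\langle B\rangle$ has eigenvalues $\pm\imath\omega_0\neq0$ in that case, say $\langle B\rangle e_0=\imath\omega_0e_0$.

Set $e=(e_0+y\bar e_0)/\sqrt{1-|y|^2}$ with small $y\in\CC$. At $\epsilon=0$ one finds $\langle\xi\rangle=(1-\langle e^{2\imath\theta(0)}\rangle)y+\Oo(|y|^2)$. If one of $T_\pm^{E_c}$ is elliptic, the coefficient of $y$ is not zero, and the implicit function theorem provides $y(\epsilon)=\Oo(\epsilon)$. Otherwise $\langle\xi\rangle/\epsilon$ is real analytic in $(\epsilon,y)$ and equals $-2\imath\omega_0y+\Oo(|y|^2)$ at $\epsilon=0$, so the theorem applies to this quotient. The change of basis affects the diagonal of \eqref{eq-normal} only at order $\epsilon^2$, which gives $\theta'_\pm(0)$.
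\qed

The function $g(\epsilon)=\langle|\xi|^2\rangle$ is real analytic and vanishes at $0$. It is not identically zero, as $T_\pm^E$ do not always commute. Hence $g=2\bar LD\,\epsilon^{2r}(1+\Oo(\epsilon))$ for some $r\in\NN$ and $D>0$. The positivity of $\theta'_\pm$ takes the place of the non-resonance conditions. Indeed, distinguishing whether or not the left side vanishes at $\epsilon=\epsilon'=0$, one gets for integers $|n|,|n'|\le4$
\begin{equation}
\label{eq-nonres}
\bigl|1-\langle e^{\imath n\theta(\epsilon)+\imath n'\theta(\epsilon')}\rangle\bigr|\;\ge\;c\,|n\epsilon+n'\epsilon'|-C\,(n^2\epsilon^2+n'^2\epsilon'^2)\;.
\end{equation}

The next lemma bounds moments of the transfer matrices. As in \cite{PF,JSS}, the oscillating terms are summed explicitly.

\begin{lemma}
\label{lem-moments}
For $|s|\le100$, $n\ge0$ and $\vv\ne0$ with $j(\vv)\le0$,
$$
\EE\,\|\Tt^z(k+n,k)\vv\|^s\;\le\;C\,\|\vv\|^s\exp\Bigl(n\Bigl[\frac{s(s+2)}4\,g+C\,|s|\,(g|\epsilon|+\eta)\Bigr]\Bigr)\;.
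$$
The same bound, without $\vv$, holds for the norm of the matrix.
\end{lemma}

\proof
By \eqref{eq-current}, the condition $j\le0$ is preserved. Write $\vv=\beta(we+\bar e)$ with $|w|\le1$. After one polymer,
$$
\frac{|\beta'|}{|\beta|}\;=\;\frac{|1+\xi w|}{\sqrt{1-|\xi|^2}}+\Oo(\eta)\;,\qquad w'\;=\;e^{2\imath\theta}\,\frac{w+\bar\xi}{1+\xi w}+\Oo(\eta)\;.
$$
Let $\approx$ denote equality up to $\Oo(|s|(g|\epsilon|+\eta))$. Since $\langle\xi\rangle=0$,
$$
\bigl\langle|\beta'/\beta|^s\bigr\rangle\;\approx\;1+\frac g4\,(2s+s^2|w|^2)+\frac{s(s-2)}4\;\Re e\bigl(\langle\xi^2\rangle w^2\bigr)\;.
$$
Set $d=\frac14s(s-2)\langle\xi^2\rangle/(1-\langle e^{4\imath\theta}\rangle)$, with $d=0$ for $\epsilon=0$. We claim that
$$
d\,\bigl\langle|\beta'/\beta|^s\,w'^2\bigr\rangle\;\approx\;d\,\langle e^{4\imath\theta}\rangle\,w^2\;.
$$
If $\langle e^{4\imath\theta(0)}\rangle\neq1$, this holds because $d=\Oo(|s|g)$. Otherwise $d=\Oo(|s|g/|\epsilon|)$ by \eqref{eq-nonres}. But then $e^{4\imath\theta_\pm}=1+\Oo(\epsilon)$, so the terms linear in $\xi$ and $\bar\xi$ average to $\Oo(\epsilon^2)$, and the claim holds again. The function $f(\vv)=|\beta|^s(1+\Re e(d\,w^2))$ is comparable to $\|\vv\|^s$ and satisfies
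$$
\langle f(T^z\vv)\rangle/f(\vv)\;\approx\;1+\frac g4\,(2s+s^2|w|^2)\;.
$$
Iteration proves the first statement. The second follows because real vectors have $j=0$.
\qed

\proofof{Theorem~\ref{theo-lyap}}
Jensen's inequality and Lemma~\ref{lem-moments} with $\eta=0$ and $s=\pm|\epsilon|$ give $\bar L\gamma=\frac12g\,(1+\Oo(\epsilon))$.
\qed

For dimers at $E_c=\lambda=\cos k$, one has $T_+^{E_c}=-\one$ and $e_0=(e^{-\imath k/2},e^{\imath k/2})/\sqrt{\sin k}$. Hence $|u_0|^2=1/\sin k$ at all sites, $|\xi_+|=|\epsilon|\cot k+\Oo(\epsilon^2)$ and $g=p_+|\xi_+|^2/p_-$. This gives the values stated after Theorem~\ref{theo-main}.

Higher orders do occur. Let $t_n=1$, and consider the potentials $a=(0,0)$ and $b=(\sqrt2,\sqrt2,\sqrt2,\sqrt2)$, whose transfer matrices at $E=0$ equal $-\one$. For the polymers $ab$ and $ba$, one has $T_+^\epsilon-T_-^\epsilon=\epsilon^2[B_b,B_a]+\Oo(\epsilon^3)$. The commutator is non-zero and off-diagonal in the basis $e_0,\bar e_0$, so $0$ has order $2$.

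Everything above has a mirror image for the left half-line, obtained by replacing $T_\pm$, $j$, $e_0$ with $T_\pm^{-1}$, $-j$, $\bar e_0$. This does not change $\tau_\pm$. It does not change $r$ and $D$ either, since they are determined by $\gamma$. We use the mirror statements freely.

\begin{lemma}
\label{lem-Weyl}
Let $\eta>0$ and $Z_k=\|\uu_+(x_k)\|^2/j(\uu_+(x_k))$. For $0<p\le50$ and an interval $I$ within distance $\eta$ of $E_c+\epsilon$,
\begin{equation}
\label{eq-Z}
\EE\,Z_k^p\;\le\;C\,(1+g/\eta)^p\;,\qquad\nu_k(I)\;\le\;C\,\eta\,Z_k\;.
\end{equation}
Furthermore, for $k\ge0$,
\begin{equation}
\label{eq-Jdecay}
\EE\,J_k(z)^2\;\le\;C\,(1+g/\eta)^2\;,\qquad\EE\,J_k(z)\;\le\;C\,(1+g/\eta)\,e^{-(cg-C\eta)k}\;.
\end{equation}
Finally, for every configuration,
\begin{equation}
\label{eq-center}
c\;\le\;\Im m\,G^{E_c+\imath\eta}(0,0)\;\le\;C\;,\qquad c\,\eta\;\le\;\mu_0([E_c-\eta,E_c+\eta])\;\le\;C\,\eta\;.
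\end{equation}
\end{lemma}

\proof
By \eqref{eq-current}, $j(\uu_+(x_k))\ge c\eta\sum_{i=1}^K\|\uu_+(x_{k+i})\|^2$. The inequality of harmonic and arithmetic means then gives
\begin{equation}
\label{eq-harm}
Z_k\;\le\;\frac C{\eta K^2}\sum_{i=1}^K\|\Tt^z(k+i,k)\|^2\;.
\end{equation}
Choose $K=\lceil(g+\eta)^{-1}\rceil$ and apply Lemma~\ref{lem-moments} to get the first bound. At $x_k$, write $\uu_+=\alpha(e+w_+\bar e)$ and $\uu_-=\beta(\bar e+w_-e)$. Then $|w_\pm|<1$, and $Z_k$ is comparable to $(1-|w_+|)^{-1}$. Therefore
$$
|\Wr|\;=\;2\,|\alpha\beta|\,|1-w_+w_-|\;\ge\;c\,\|\uu_+(x_k)\|\,\|\uu_-(x_k)\|\,/\,Z_k\;.
$$
Thus $|G^z(n,n)|\le CZ_k$ for $n$ at bounded distance from $x_k$, which bounds $\nu_k(I)$. Set $\varrho=\|\uu_-(x_1)\|/\|\uu_-(x_{k+1})\|$. By \eqref{eq-J}, $J_k^+\le CZ_{k+1}\varrho^2$ and $J_k^+\le J_0^+\le CZ_1$. Hence $J_k^+\le C(Z_1+Z_{k+1})\varrho^{\frac12}$. The direction of $\uu_-(x_1)$ is independent of $\Tt^z(k+1,1)$, so Lemma~\ref{lem-moments} with $s=-1$ bounds $\EE\,\varrho$. The Cauchy-Schwarz inequality gives \eqref{eq-Jdecay}.

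In the basis $e_0,\bar e_0$ the matrices $T_\pm^{E_c}$ are unitary, so that
\begin{equation}
\label{eq-apriori}
\|\Tt^z(k+i,k)\|\;\le\;C\,e^{C|z-E_c|\,|i|}\;.
\end{equation}
For $\epsilon=0$, \eqref{eq-harm} and its mirror image hence give $\|\uu_\pm(n)\|^2\le C|j(\uu_\pm(n))|$ for all $n$. This proves the upper bounds in \eqref{eq-center}. It also implies $|u_-(0)|\ge c\|\uu_-(0)\|$, so $\Im m\,G^z(0,0)\ge J_0^+\ge c$ by \eqref{eq-J}. By the upper bound on $\mu_0$, energies with $|E-E_c|>K\eta$ contribute at most $C/K$ to $\Im m\,G^z(0,0)$. A large constant $K$ gives the remaining inequality.
\qed

\begin{lemma}
\label{lem-shell}
Let $\Delta=E_c\pm[\epsilon,2\epsilon]$ with $0<\epsilon\le\epsilon_0$, and $\ell=\epsilon^{-2r}$. Then $\Mm_N(\Delta)^2\le C\,\epsilon\,\ell^2/N^2$.
\end{lemma}

\proof
Divide $\Delta$ into $M=\lceil\epsilon\ell\rceil$ equal intervals. We check the hypotheses of Lemma~\ref{lem-double} with $\pi_{\pm L}=\frac12$. By \eqref{eq-Z}, one can take $\bar\nu=C/\ell$. With $A=\Tt^E(k,k-L)$ and $A'=\Tt^E(k+L,k)$, one has $4\det S_k=\det(\one+(A'A)^tA'A)\ge\|A'A\|^2$. So
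$$
F_k\;\le\;4\,(\|A\|^2+\|A'\|^2)\,\|A'A\|^{-2}\;.
$$
Use the Cauchy-Schwarz inequality and Lemma~\ref{lem-moments} with $s=\pm\frac13$. As $\frac7{36}-2\cdot\frac5{36}<0$, this gives $\EE\,F_k^{1/12}\le Ce^{-cL/\ell}$. Hence one can take $\delta=Ce^{-cL/\ell}$.

Let $L\ge C\ell$, so that $\delta$ is small. By \eqref{eq-apriori}, the polynomial $\Tr\,S_k-\delta\det S_k$ is at least $1$ at $E_c$, and has modulus at most $Ce^{C\epsilon L}$ for $|z-E_c|\le4\epsilon$. Jensen's formula for the number of zeros gives $M'\le C\epsilon L$. With $L=\lfloor|k|/2\rfloor$, we conclude that
$$
\sum_I\EE\,Q_I(k)^2\;\le\;C\,\frac\epsilon\ell\;e^{-c|k|/\ell}\;.
$$
For $|k|\le C\ell$ this also holds, by the trivial bound $M\bar\nu^2$. Multiply by $k^2$, sum over $k$, and apply Lemma~\ref{lem-orth} together with $\mu_0(\Delta)\le C\epsilon$.
\qed

\proofof{Theorem~\ref{theo-tail}}
Let $E_c$ have order $r'$. Use \eqref{eq-center} for $|\epsilon|\le N^{-\frac1{2r'}}$, and Lemma~\ref{lem-shell} on the dyadic intervals beyond. The resulting series is geometric, and so
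$$
\Mm_N([E_c-\epsilon_0,E_c+\epsilon_0])^2\;\le\;C\,N^{-\frac1{2r'}}\;.
$$
Proposition~\ref{prop-noncrit} covers the rest of the spectrum.
\qed

The proof shows that $\Mm_N(\{\dist(E,\Ee)\ge\frac14\epsilon_0\})^2\le CN^{-\frac1{2r}-c}$. Split $|0\rangle$ spectrally along this set, and use \eqref{eq-Planch} for one part and the spectral theorem for the other. This gives
\begin{equation}
\label{eq-far}
\EE\int_{\dist(E,\Ee)\ge\frac12\epsilon_0}dE\;J_N\bigl(E+\tfrac\imath T\bigr)\;\le\;C\,N^{-\frac1{2r}-c}+\frac CT\;.
\end{equation}
We close the section with a lower bound, by a variant of Guarneri's argument \cite{Gua}.

\begin{lemma}
\label{lem-lower}
For $N\ge C$ and $T\ge CN$, one has $\EE\,\bar P_T(N)\ge c\,N^{-\frac1{2r}}$.
\end{lemma}

\proof
Let $E_c\in\Ee$, $\eta=1/T$, $\ell=KN\le T$ and $\epsilon=\ell^{-\frac1{2r}}$. We integrate $J_N=\Im m\,G^z(0,0)-\eta\|(1-\chi_N)G^z|0\rangle\|^2$ over $|E-E_c|\le\epsilon$. By \eqref{eq-center}, the first term gives at least $c\epsilon$. In the second, the spectral part of $|0\rangle$ outside $\Delta=[E_c-2\epsilon,E_c+2\epsilon]$ gives at most $C\eta$, again by \eqref{eq-center}. Divide $\Delta$ into intervals $I$ of length comparable to $1/\ell\ge\eta$. If $\mu_{0n}$ is the spectral measure of the pair $|0\rangle,|n\rangle$, then
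$$
\eta\int_\RR\frac{dE}\pi\,|\langle n|G^z1_\Delta(H)|0\rangle|^2\;=\;\int_{\Delta^2}\frac{4\eta^2\,\mu_{0n}(dE)\,\mu_{0n}(dE')}{4\eta^2+(E-E')^2}\;\le\;C\sum_I\nu_0(I)\,\nu_k(I)
$$
for $n$ in the $k$th polymer. By \eqref{eq-Z}, the sum over $|k|\le N$ has expectation at most $CN\epsilon/\ell=C\epsilon/K$. Now fix $K$ large.
\qed


\section{Diffusion approximation near a critical energy}
\label{sec-diff}

Fix $E_c\in\Ee$, let $T$ be large, and set
$$
\eta=\frac1T\;,\qquad h=\frac{\eta\,\langle\tau\rangle}2=\frac{\bar L}{VT}\;,\qquad\kappa=2DVT\,\epsilon^{2r}\;,
$$
so that $g=h\kappa\,(1+\Oo(\epsilon))$. In this section $z=E_c+\epsilon+\imath\zeta\eta$ with $\Re e\,\zeta=1$. In the basis $e(\epsilon),\overline{e(\epsilon)}$, define
$$
Y_k\;=\;U_{-\Theta_k}\,\Tt^z(k+1,1)\;,\qquad\Theta_k\;=\;\theta_{\sigma_1}(\epsilon)+\ldots+\theta_{\sigma_k}(\epsilon)\;.
$$
Normalize $\uu_+(x_1)=e+w\bar e$, and set ${\bf y}=Y_k(1,w)$ and $\Xi=(w,{\bf y})\in\CC^3$.

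The continuum counterpart of $Y_k$ is the solution $\Yy_x$ of \eqref{eq-SDE} at $x=hk$. The imaginary part of $\zeta$ can be absorbed in a factor $U_\theta$ and a rotation of $dW$, so it does not affect the following bounds. By It\^o's formula, $\det\Yy_x=1$, and every solution $(\alpha,\beta)$ satisfies
\begin{equation}
\label{eq-currentSDE}
d(|\alpha|^2-|\beta|^2)\;=\;-2\,(|\alpha|^2+|\beta|^2)\,dx\;.
\end{equation}
In particular $|\Yy_{22}|^2-|\Yy_{12}|^2\ge e^{2x}$. It\^o's formula also gives $\EE\|\Yy_x\|^p\le C_pe^{C_p(1+\kappa)x}$ and $\EE|\Yy_{22}|^{-1}\le e^{-(1+\kappa/4)x}$. For any matrix $Y$ of determinant $1$ and $(\alpha,\beta)=Y(1,w)$, one has the Weyl disc identity
\begin{equation}
\label{eq-disc}
w+\frac{Y_{21}}{Y_{22}}\;=\;\frac{\beta/\alpha}{Y_{22}^2\,\bigl(1-\frac{Y_{12}}{Y_{22}}\frac\beta\alpha\bigr)}\;.
\end{equation}
The non-empty compact sets $\{w\,|\,|\alpha_x|\ge|\beta_x|\}$ are nested by \eqref{eq-currentSDE}, and have diameter at most $4e^{-2x}$ by \eqref{eq-disc}. Their intersection is the point $w$ used in \eqref{eq-Psi}. The argument leading to \eqref{eq-Z} gives $\EE(1-|w|)^{-p}\le C_p(1+\kappa)^p$. We set $\Xi_\infty=(w,\Yy_x(1,w))$.

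Two energies $z,z'$ are treated together, with primes marking the data of $z'$. We always take $\zeta=1$ and $|\epsilon|,|\epsilon'|\ge T^{-\frac3{4r}}$, and assume one of the following.

\vspace{.2cm}

(A) $\zeta'=1$ and $|\epsilon\pm\epsilon'|\ge T^{-\frac3{4r}}$. Then $\Yy,\Yy'$ are driven by independent Brownian motions.

(B) $\epsilon'=\epsilon$. Then $\Yy,\Yy'$ are driven by the same Brownian motion.

\vspace{.2cm}

\noindent Let $x\ge0$ with $|x-hk|\le h$, and set
$$
\bar\kappa=1+\max\{\kappa,\kappa'\}\;,\qquad\vartheta=\frac{1+\min\{\kappa,\kappa'\}}{\bar\kappa}\;,\qquad\Pi=|\zeta'|\,\bar\kappa\,e^{\bar\kappa x}\;.
$$
The letter $\Rr$ stands for any quantity of the form $C\,\Pi^C\,T^{-c\vartheta}$.

\begin{proposi}
\label{prop-coupling}
There is $b>0$ such that, whenever $\Pi\le T^b$, the pairs $(\Xi,\Xi')$ and $(\Xi_\infty,\Xi'_\infty)$ can be coupled at distance at most $\Rr$ in $L^4$.
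\end{proposi}

\proof
Let $K=\lceil b\log T/(h\bar\kappa)\rceil+1\ge k$, and $w^K=-(Y_K)_{21}/(Y_K)_{22}$. By \eqref{eq-current}, a negative current grows in modulus by a factor of at least $1+c\eta$ every two sites. So $|(Y_K)_{22}|^2-|(Y_K)_{12}|^2\ge\max\{1,ce^{chK}\}$, and \eqref{eq-disc} yields
$$
|w-w^K|\;\le\;C\,\min\bigl\{e^{-chK}\,,\;Z_{K+1}\,|(Y_K)_{22}|^{-2}\bigr\}\;.
$$
For bounded $\kappa$ use the first bound. For large $\kappa$ use the fourth root of the second, with \eqref{eq-Z} and Lemma~\ref{lem-moments} for $s=-1$. In both cases
$$
\EE\,|w-w^K|\;\le\;C\,\bar\kappa\,e^{-c(1+\kappa)hK}\;\le\;C\,\bar\kappa\,T^{-cb\vartheta}\;.
$$
Since $\EE\|Y_k\|^{16}\le C\,\Pi^C$, replacing $w$ by $w^K$ changes $\Xi$ by at most $\Rr$ in $L^1$. The same holds for $\Xi'$ and for the continuum variables.

Let $\varphi$ be a $1$-Lipschitz function on $\CC^6$ vanishing at $0$, and mollify it at scale $T^{-b}$. After the replacement, $\varphi(\Xi,\Xi')$ is a function of $Y_k,Y_K,Y_k',Y_K'$. Cut it off smoothly where a denominator is smaller than $1$ or one of the norms exceeds $T^{C'b}$. For large $C'$, independent of $b$, the two modifications change the expectations by $\Oo(T^{-b})$. The resulting function has $C^4$ norm at most $CT^{Cb}$. By Lemma~\ref{lem-average} in the appendix, its discrete and continuum expectations differ by $\Oo(T^{Cb-c})$. Passing from $hk$ to $x$ costs $\Oo(T^{Cb-\frac12})$. Fix $b$ so small that these exponents are negative. Kantorovich duality now gives a coupling at distance $\Rr$ in $L^1$, and interpolation with the sixteenth moments gives the same in $L^4$.
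\qed

For case (B), introduce the polarized quantity
$$
J_k(z,z')\;=\;\frac{z-\bar z'}{2\imath}\;\langle0|(G^{z'})^*\chi_k\,G^z|0\rangle\;,\qquad|J_k(z,z')|\;\le\;|\zeta'|\,(J_k(z)+J_k(z'))\;.
$$

\begin{coro}
\label{coro-J}
Let $\Pi\le T^b$. In case {\rm (A)},
$$
\bigl|\,\EE\,\bigl(J_k(z)-\pi\rho\,\Psi(\kappa,x)\bigr)\bigl(J_k(z')-\pi\rho\,\Psi(\kappa',x)\bigr)\bigr|\;\le\;\Rr\;.
$$
In case {\rm (B)}, $|\EE\,J_k(z,z')-\tilde\Psi(\kappa,x,\zeta')|\le\Rr$ for a function $\tilde\Psi$ not depending on $T$, with $\tilde\Psi(\kappa,x,1)=\Psi(\kappa,x)/V$.
\end{coro}

\proof
Condition on $(\sigma_0,x_0)$. The two half-lines are independent, and we apply Proposition~\ref{prop-coupling} on each. Write $w_+=w$, and $w_-$ for its mirror image, so that $\uu_-(x_0)=\bar e_0+w_-e_0+\Oo(\epsilon)$. In case (B), and in particular for $z'=z$, the polarized forms of \eqref{eq-current} and \eqref{eq-J} read
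$$
J_k^+(z,z')\;=\;\Phi\,\overline{\Phi'}\;\bigl({\bf y}_1\overline{{\bf y}_1'}-{\bf y}_2\overline{{\bf y}_2'}\bigr)\;,
$$
where $\Phi$ is $u_-(0)/\Wr$ up to a fixed phase. Comparing $u_-$ with $u_0$ on the central polymer gives
$$
\Phi\;=\;\frac{\overline{u_0(0)}+w_-u_0(0)}{2\,(1-e^{2\imath\theta_{\sigma_0}(0)}\,w_+w_-)}+\Oo\bigl(|z-E_c|\,Z_1^2\bigr)\;.
$$
The resulting expression for $J_k^+$ is Lipschitz in its variables, with a constant that is at most cubic in the quantities $(1-|w_+|)^{-1}$ and quadratic in the $\|{\bf y}\|$. By H\"older's inequality, $J_k^+$ is within $\Rr$ in $L^2$ of the same expression in the continuum variables. So is $J_k^-$. This proves the estimate in case (B).

In case (A), the continuum versions of $J_k(z)$ and $J_k(z')$ are independent, so it remains to compute their means. Multiplying $W$ by a constant phase rotates $w_+$ and leaves $|\alpha_x|,|\beta_x|$ unchanged. Averaging first over the phase of $w_+$ and then over that of $w_-$ turns $|\Phi|^2$ into $\frac14|u_0(0)|^2(1+|w_-|^2)/(1-|w_+w_-|^2)$. Each half-line therefore contributes $\frac\pi2\rho\,\Psi$.
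\qed

The function $\Psi$ is positive, and it is continuous and decreasing in $x$ by \eqref{eq-currentSDE}. Symmetrizing \eqref{eq-Psi} in $w,\tilde w$ shows that $\Psi(\kappa,0)=1$. Letting $T\to\infty$ in \eqref{eq-Jdecay} at fixed $\kappa$ and $x$ gives
\begin{equation}
\label{eq-Psidecay}
\Psi(\kappa,x)\;\le\;C\,(1+\kappa)\,e^{-(c\kappa-C)x}\;.
\end{equation}
The self-averaging in the energy now follows.

\begin{coro}
\label{coro-self}
Let $\Lambda=(\log T)^{\frac16}$ and $\Lambda^{-1}\le x\le\Lambda$. For every measurable $I\subset[-\epsilon_0,\epsilon_0]$,
$$
\EE\,\Bigl|\int_Id\epsilon\;\Bigl(J_k\bigl(E_c+\epsilon+\tfrac\imath T\bigr)-\pi\rho\,\Psi(\kappa,x)\Bigr)\Bigr|\;\le\;C\,T^{-\frac1{2r}}\,e^{-c\Lambda}\;.
$$
\end{coro}

\proof
Where $\kappa>\Lambda^2$, bound the two terms separately by \eqref{eq-Jdecay} and \eqref{eq-Psidecay}. For the rest, write the second moment as a double integral. Pairs $(\epsilon,\epsilon')$ not covered by case (A) have measure at most $T^{-\frac1r-c}$, and the expected integrand is $\Oo(\Lambda^4)$ there. For the others, Corollary~\ref{coro-J} applies with $\Rr\le C\exp(C\Lambda^3-c\Lambda^4)$.
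\qed


\section{Proof of the asymptotics for random polymer models}
\label{sec-proof}

Part (iii) of Theorem~\ref{theo-main} and the upper bound in (ii) follow from Theorem~\ref{theo-tail} and \eqref{eq-ball}. For (i), we first establish an almost sure form of the tail bound.

\begin{lemma}
\label{lem-astail}
For every $\alpha\in(0,1)$, almost surely $P_t(N)\le C_\omega\,N^{-\frac1{2r}}(1+t/N)^\alpha$ for all $t,N>0$.
\end{lemma}

\proof
It suffices to bound $\sup_{t\le T}P_t(2N)$ when $N\le T$ are large powers of $2$. By Theorem~\ref{theo-tail} and the Borel-Cantelli lemma, $\sup_tP_t(N)\le C_\omega N^{-\frac1{2r}}\log^2N$. This settles the case $(T/N)^\alpha\ge\log^2N$, and leaves $\Oo(\log\log N)$ values of $T$ for each $N$.

For these, apply Proposition~\ref{prop-fixedtime} with $\delta=N^{-\frac1{2r}}(T/N)^\alpha$. Its first term is at most $C\delta$ by \eqref{eq-center}. In the second, the energies with $\dist(E,\Ee)\ge\epsilon_0$ contribute at most $C_\omega N^{-\frac1{2r}}$, by \eqref{eq-far} and the Borel-Cantelli lemma. For each $E_c\in\Ee$, it remains to bound
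$$
\Ii\;=\;N^{\frac1{2r}}\;\frac TN\int_{\delta<|\epsilon|<\epsilon_0}d\epsilon\;J_N\bigl(E_c+\epsilon+\tfrac\imath T\bigr)\;.
$$
Let $\Ii_\infty$ be the same expression with $\pi\rho\,\Psi(\kappa,hN)$ in place of $J_N$. By \eqref{eq-Jdecay} and \eqref{eq-Psidecay},
$$
\EE\,\Ii+\Ii_\infty\;\le\;C\,\frac{T^2}{N^2}\int_{(T/N)^\alpha}^\infty ds\;s^{2r}e^{-cs^{2r}}\;\le\;C\,e^{-c(T/N)^\alpha}\;.
$$
Use this if $hN<\Lambda^{-1}$, and Corollary~\ref{coro-self} otherwise. Either way $\EE|\Ii-\Ii_\infty|\le C\exp(-c\Lambda^\alpha)$. This is summable over our pairs $(N,T)$, so $\Ii\le C_\omega$.
\qed

\proofof{Theorem~\ref{theo-main}(i)}
Set $\beta=q-\frac1{2r}$, fix $\alpha<\min\{1,\beta\}$, and let $\hat M(t)=\int_0^\infty dy\,qy^{q-1}P_t(y)$ be the $q$th moment of $|\hat X|$.

We begin with its time average. By \eqref{eq-Planch}, \eqref{eq-far} and Corollary~\ref{coro-self}, for every $y>0$,
\begin{equation}
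\label{eq-profile}
T^{\frac1{2r}}\,\bar P_T(yT)\;\longrightarrow\;\sum_{E_c\in\Ee}\rho\,(2DV)^{-\frac1{2r}}\int_\RR ds\;\Psi\bigl(s^{2r},y\bar L/V\bigr)
\end{equation}
in $L^1$, with an error that is summable along geometric sequences. So, almost surely, \eqref{eq-profile} holds along $T=a^n$ for all rational $a>1$ and $y>0$. Now $T\bar P_T(N)$ increases in $T$ and decreases in $N$, and the limit is continuous in $y$. Hence \eqref{eq-profile} holds almost surely for all $y$ as $T\to\infty$. By Lemma~\ref{lem-astail} and \eqref{eq-ball}, its left side is at most $C_\omega\,y^{-\frac1{2r}-\alpha}e^{-cy}$ for $T\ge1$. Multiply by $qy^{q-1}$ and integrate. Dominated convergence shows that $K_{q,r}$ is finite and that
$$
\int_0^\infty\frac{dt}{T/2}\;e^{-\frac{2t}T}\,\hat M(t)\;\sim\;A\;\Gamma(\beta+1)\,(T/2)^\beta\;,\qquad A\;=\;\bar L^{-q}K_{q,r}\sum_{E_c\in\Ee}\rho\,V^\beta D^{-\frac1{2r}}\;>\;0\;.
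$$
As $\hat M\ge0$, Karamata's Tauberian theorem \cite[XIII.5]{Fel} turns this into
\begin{equation}
\label{eq-Cesaro}
\int_0^tds\;\hat M(s)\;\sim\;\frac A{\beta+1}\;t^{\beta+1}\;.
\end{equation}

Next we show that $\hat M$ oscillates slowly. Let $0<\delta<1$, let $t$ be large and $t\le s\le2t$. Split $|\hat X|^q$ into $\min\{|\hat X|,\delta t\}^q$ and a remainder. By Lemma~\ref{lem-astail}, the first part contributes at most $C_\omega\delta^{\beta-\alpha}t^\beta$ to $\hat M(s)$. With \eqref{eq-ball}, the same lemma gives $\hat M(s)\le C_\omega t^\beta$. The increments of the remainder at the $k$th polymer are at most $C|k|^q/(\delta t)$. As in \eqref{eq-Heis}, its contribution thus has time derivative at most $C\hat M(s)/(\delta t)$ in modulus. Consequently
$$
|\hat M(s)-\hat M(t)|\;\le\;C_\omega\,(\delta^{\beta-\alpha}+\delta)\,t^\beta\;,\qquad t\le s\le(1+\delta^2)\,t\;.
$$
Average over these $s$, use \eqref{eq-Cesaro}, and let first $t\to\infty$ and then $\delta\to0$. This proves that $t^{-\beta}\hat M(t)\to A$ almost surely. By the law of large numbers $x_k/k\to\bar L$, and therefore $t^{-\beta}M_q(t)\to\bar L^qA$.

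The same argument applies to $\EE\,\hat M$, with Theorem~\ref{theo-tail} in place of Lemma~\ref{lem-astail}. It gives $t^{-\beta}\EE\,\hat M(t)\to\EE A$, so $t^{-\beta}\hat M(t)\to A$ in $L^1$ by Scheff\'e's lemma. As $M_q\le C(\hat M+1)$, the convergence of $t^{-\beta}M_q(t)$ holds in $L^1$ too.
\qed

From now on $q=\frac1{2r}$. For real $N\ge2$, set
$$
f_N(s)\;=\;N^q\int_1^2dy\;\EE\,P_{sN}(yN)\;,\qquad s\ge0\;.
$$
These functions vanish at $0$. By Theorem~\ref{theo-tail} and the commutator estimate in \eqref{eq-Heis}, they are bounded and Lipschitz, uniformly in $N$. The next lemma says that they hardly depend on $N$. This will convert an average over length scales into an average over time.

\begin{lemma}
\label{lem-scaling}
There is $a\in(0,1)$ such that $|f_{N'}(s)-f_N(s)|\le CN^{-a}$ for $N\le N'\le N^2$ and $s\le N^a$.
\end{lemma}

\proof
Let $S=N^a$, $T=SN'$, $\Re e\,\zeta'=1$, $|\Im m\,\zeta'|\le S^2$ and $p=(1+\bar\zeta')/S$. By Plancherel's theorem,
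$$
p\int_0^\infty ds\;e^{-ps}f_{N'}(s)\;=\;N'^q\int_1^2dy\int_\RR\frac{dE}\pi\;\EE\,J_{yN'}\bigl(E+\tfrac\imath T\,,\,E+\tfrac{\imath\zeta'}T\bigr)\;.
$$
Near $E_c\in\Ee$, use $\kappa$ as integration variable. Neither $x=hyN'=y\bar L/(VS)$ nor the measure $N'^qd|\epsilon|=(2DVS)^{-q}d(\kappa^q)$ depends on $N'$. Fix $a'>0$. By \eqref{eq-far} and \eqref{eq-Jdecay}, the energies with $\dist(E,\Ee)\ge\epsilon_0$ or $|\epsilon|<T^{-\frac3{4r}}$ contribute $\Oo(N^{Ca-c})$. Those with $\kappa x>a'\log N$ contribute $\Oo(N^{Ca-ca'})$. For the others, $\Pi\le CN^{C(a+a')}$ and $\vartheta=1$. By Corollary~\ref{coro-J}, the integrand can there be replaced by $\tilde\Psi$ at the cost $\Oo(N^{C(a+a')-c})$. What is left does not depend on $N'$.

Choose first $a'$ and then $a$ small. Let $d(s)=e^{-2s/S}(f_{N'}(s)-f_N(s))$, extended by zero to $s<0$. We have shown that its Fourier transform is $\Oo(S^{-2})$ on $[-S,S]$. Convolve $d$ with $\frac S2\phi(\frac S2\,\cdot)$, where $\phi$ is as in Section~\ref{sec-strategy}. The result is $\Oo(S^{-1})$. It differs from $d$ by $\Oo(S^{-1})$, because $d$ is uniformly Lipschitz.
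\qed

\proofof{the lower bound in Theorem~\ref{theo-main}(ii)}
By Lemma~\ref{lem-lower}, $\frac2S\int_0^\infty ds\,e^{-2s/S}f_N(s)\ge c$ for all large $N$ and $S$. Since $f_N$ is bounded, there is a constant $C'$ such that $\int_{S/C'}^{C'S}f_N(s)\frac{ds}s\ge c'>0$. Take $N=\sqrt t$, substitute $y=t/s$ and apply Lemma~\ref{lem-scaling}:
$$
\EE\,M_q(t)\;\ge\;q\int_0^\infty\frac{dy}y\;y^q\,\EE\,P_t(y)\;\ge\;q\int_1^{N^a}\frac{ds}s\;f_{t/s}(s)\;\ge\;q\int_1^{N^a}\frac{ds}s\;f_N(s)-C\;.
$$
The last integral is at least $c\log t$ for large $t$.
\qed


\section*{Appendix: averaging of the fast phases}

We keep the notation of Section~\ref{sec-diff}, and form the block diagonal matrices $\YY_k=Y_k\oplus Y_k'$ and $\YY^\infty_x=\Yy_x\oplus\Yy_x'$. Derivatives refer to real coordinates. The proof below is Lindeberg's method, combined with averaging over blocks of intermediate length as in \cite{KVV}.

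\begin{lemma}
\label{lem-average}
Assume {\rm (A)} or {\rm (B)}. Let $b$ be small, $\bar\kappa,|\zeta'|\le T^b$, $k\le K$ and $\bar\kappa hK\le2b\log T$. Then, for large $T$ and with $c,C$ independent of $b$,
$$
\bigl|\,\EE f(\YY_k,\YY_K)-\EE f(\YY^\infty_{hk},\YY^\infty_{hK})\bigr|\;\le\;T^{Cb-c}\,\|f\|_{C^4}\;.
$$
\end{lemma}

\proof
The pair formed by $\YY_i$ and $(\Theta_i,\Theta_i')$ is a Markov chain. Start it from an arbitrary matrix $\YY$ and arbitrary phases. We claim that, for a function $f$ of one matrix and $n\le K$,
\begin{equation}
\label{eq-onetime}
|\EE f(\YY_n)-\EE f(\YY^\infty_{hn}\YY)|\;\le\;T^{Cb-c}\,(1+\|\YY\|)^4\,\|f\|_{C^4}\;.
\end{equation}
Up to step $K$, both matrix products have moments of order at most ten bounded by $T^{Cb}$. So averaging over the linear flow $\YY^\infty$ increases $C^4$ norms by at most $T^{Cb}$. The lemma then follows by applying \eqref{eq-onetime} first between $k$ and $K$, and then between $0$ and $k$. In the proof of \eqref{eq-onetime}, the symbol $\tilde\Oo$ hides a factor $T^{Cb}(1+\|\YY\|)^4\|f\|_{C^4}$.

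By \eqref{eq-normal}, one step is given by $Y_{i+1}=(\one+U_{-\Theta_i}A\,U_{\Theta_i})Y_i$, where, with the data of the polymer $\sigma_{i+1}$,
$$
A\;=\;\begin{pmatrix}0&\bar\xi\\ \xi&0\end{pmatrix}+\frac{|\xi|^2}2\,\one+\imath\,\zeta\eta\,B+\Oo\bigl(T^{Cb-1-\frac1{2r}}\bigr)\;.
$$
The conjugation multiplies the off-diagonal entries by $e^{\pm2\imath\Theta_i}$. Set $f_i(\YY)=\EE f(\YY^\infty_{h(n-i)}\YY)$, and let $\Ll$ be the generator of $\YY^\infty$. Expand $f_{i+1}(\YY_{i+1})$ to second order around $\YY_i$ and average over $\sigma_{i+1}$. The term linear in $\xi$ drops out. One has $\langle|\xi|^2\rangle=h\kappa(1+\Oo(\epsilon))$, and the diagonal of $\imath\zeta\eta\langle B\rangle$ is $h\zeta(-1,1)$. Hence the terms free of phases add up to $h\Ll f_{i+1}$. This cancels against $f_{i+1}-f_i$ up to order $h^2$. Summing over $i$, we find
$$
\EE f(\YY_n)-\EE f(\YY_{hn}^\infty\YY)\;=\;h\sum_\phi\sum_{i<n}\EE\bigl(e^{\imath\phi_i}\,(\Ll_\phi f_{i+1})(\YY_i)\bigr)+\tilde\Oo\bigl(T^{-\frac1{2r}}\bigr)\;.
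$$
Here $\pm\phi$ runs through $2\Theta$, $4\Theta$, $2\Theta'$, $4\Theta'$, $2\Theta\pm2\Theta'$ in case (A), and through $2\Theta$, $4\Theta$ in case (B). Each $\Ll_\phi$ is a differential operator of order at most two, whose coefficients are polynomials of degree at most two with coefficients $\Oo(T^{Cb})$.

Fix $\phi$. Its increments are independent, and the mean $\chi$ of $e^{\imath(\phi_{i+1}-\phi_i)}$ satisfies $|1-\chi|\ge cT^{-\frac34}$ by \eqref{eq-nonres}. Divide the sum over $i$ into blocks of length $M=\lceil T^{\frac78}\rceil$, and in each block replace $(\Ll_\phi f_{i+1})(\YY_i)$ by its value at the first index. Within a block, $\YY_i$ moves by at most $T^{Cb}\sqrt{Mh}\,\|\YY\|$ in $L^2$, because the terms linear in $\xi$ are martingale differences. The change of the function $\Ll_\phi f_i$ is controlled by $Mh\,\Ll_\phi\Ll f_i$, which involves four derivatives. So the replacement costs $\tilde\Oo(\sqrt{Mh})=\tilde\Oo(T^{-\frac1{16}})$ in total. Conditionally on the first index of a block, the phases then sum to a geometric series in $\chi$, of modulus at most $2/|1-\chi|$. All blocks together thus contribute $\tilde\Oo(T^{\frac34}/M)=\tilde\Oo(T^{-\frac1{16}})$.
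\qed


\begin{thebibliography}{DWP}

\bibitem[BR]{BR} S. Bachmann, W. De Roeck, {\sl From the Anderson model on a strip to the DMPK equation and random matrix theory}, J. Stat. Phys. {\bf 139} (2010).

\bibitem[Ber]{Ber} V. L. Berezinskii, {\sl Kinetics of a quantum particle in a one-dimensional random potential}, Sov. Phys. JETP {\bf 38} (1974).

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, {\sl Real Algebraic Geometry}, Springer, 1998.

\bibitem[BDF]{BDF} V. Bucaj, D. Damanik, J. Fillman, V. Gerbuz, T. VandenBoom, F. Wang, Z. Zhang, {\sl Localization for the one-dimensional Anderson model via positivity and large deviations for the Lyapunov exponent}, arXiv:1706.06135.

\bibitem[BG]{BG} S. De Bi\`evre, F. Germinet, {\sl Dynamical localization for the random dimer Schr\"odinger operator}, J. Stat. Phys. {\bf 98} (2000).

\bibitem[DSS]{DSS} D. Damanik, R. Sims, G. Stolz, {\sl Localization for discrete one-dimensional random word models}, J. Funct. Anal. {\bf 208} (2004).

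\bibitem[DT]{DT} D. Damanik, S. Tcheremchantsev, {\sl Quantum dynamics via complex analysis methods: general upper bounds without time-averaging and tight lower bounds for the strongly coupled Fibonacci Hamiltonian}, J. Funct. Anal. {\bf 255} (2008).

\bibitem[DL]{DL} L. Dumaz, C. Labb\'e, {\sl The 1d stochastic Dirac operator}, arXiv:2611.25233.

\bibitem[DWP]{DWP} D. H. Dunlap, H.-L. Wu, P. W. Phillips, {\sl Absence of localization in a random-dimer model}, Phys. Rev. Lett. {\bf 65} (1990).

\bibitem[Fel]{Fel} W. Feller, {\sl An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed., Wiley, 1971.

\bibitem[Fur]{Fur} H. Furstenberg, {\sl Noncommuting random products}, Trans. Amer. Math. Soc. {\bf 108} (1963).

\bibitem[Gou]{Gou} S. Gou\"ezel, {\sl Exponential bounds for random walks on hyperbolic spaces without moment conditions}, Tunisian J. Math. {\bf 4} (2022).

\bibitem[Gua]{Gua} I. Guarneri, {\sl Spectral properties of quantum diffusion on discrete lattices}, Europhys. Lett. {\bf 10} (1989).

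\bibitem[HN]{HN} P. D. Hislop, F. Nakano, {\sl Eigenvalue statistics for random polymer models: localization and delocalization}, arXiv:2508.21215.

\bibitem[JS]{JS} S. Jitomirskaya, H. Schulz-Baldes, {\sl Upper bounds on wavepacket spreading for random Jacobi matrices}, Commun. Math. Phys. {\bf 273} (2007), arXiv:math-ph/0607029.

\bibitem[JSS]{JSS} S. Jitomirskaya, H. Schulz-Baldes, G. Stolz, {\sl Delocalization in random polymer models}, Commun. Math. Phys. {\bf 233} (2003).

\bibitem[JZ]{JZ} S. Jitomirskaya, X. Zhu, {\sl Large deviations of the Lyapunov exponent and localization for the 1D Anderson model}, Commun. Math. Phys. {\bf 370} (2019).

\bibitem[KL]{KL} P. L. Krapivsky, J. M. Luck, {\sl Dynamics of a quantum particle in low-dimensional disordered systems with extended states}, arXiv:1101.2101.

\bibitem[KVV]{KVV} E. Kritchevski, B. Valk\'o, B. Vir\'ag, {\sl The scaling limit of the critical one-dimensional random Schr\"odinger operator}, Commun. Math. Phys. {\bf 314} (2012).

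\bibitem[LWZ]{LWZ} L. Li, W. Wang, S. Zhang, {\sl Upper and lower bounds for the quantum dynamics of one-dimensional divergence-type random Jacobi operators}, arXiv:2601.08796.

\bibitem[MS]{MS} D. Macera, S. Sodin, {\sl Anderson localisation for quasi-one-dimensional random operators}, arXiv:2110.00097.

\bibitem[NX]{NX} F. Nakano, X. Xia, {\sl Exact transport exponents for random mosaic operators}, arXiv:2611.32132.

\bibitem[PF]{PF} L. Pastur, A. Figotin, {\sl Spectra of Random and Almost-Periodic Operators}, Springer, 1992.

\bibitem[SV]{SV} C. Sadel, B. Vir\'ag, {\sl A central limit theorem for products of random matrices and GOE statistics for the Anderson model on long boxes}, arXiv:1411.1040.

\bibitem[Sch]{Sch} H. Schulz-Baldes, {\sl Lyapunov exponents at anomalies of {\rm SL}$(2,\RR)$-actions}, Oper. Theory Adv. Appl. {\bf 174} (2007).

\bibitem[SVW]{SVW} C. Shubin, R. Vakilian, T. Wolff, {\sl Some harmonic analysis questions suggested by Anderson-Bernoulli models}, Geom. Funct. Anal. {\bf 8} (1998).

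\end{thebibliography}

\end{document}
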